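\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Sb}{\overline{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\td}{td}

\title[cusp forms of irregular weight]
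{On the dimension of spaces of cusp forms of irregular weight on an arbitrary Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of holomorphic cusp forms whose weight grows along a ray outside the range of the discrete series. The bound saves a full power of the weight. It holds for every irreducible arithmetic quotient of a bounded symmetric domain, compact or not, including the exceptional ones.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our aim is to estimate spaces of holomorphic cusp forms in the weights where no dimension formula is available, for all groups of Hermitian type at once (Theorem \ref{thm:main}). We first state the result, and then describe the four propositions from which it follows.

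Let $\bG$ be a simply connected almost $\bQ$-simple group, and let $K$ be a maximal compact subgroup of $G=\bG(\bR)$. We assume that $G/K$ is a bounded symmetric domain of positive dimension. Compact factors of $G$ are allowed. Write $\mathfrak{g}_{\bC}=\fp^-\oplus\mathfrak{k}_{\bC}\oplus\fp^+$, and choose a maximal torus $T\subset K$ and a positive system containing the roots of $\fp^+$. Let $\rho$ and $\rho_c$ be the half sums of the positive roots of $G$ and of $K$, and let $\zeta$ be the sum of the roots of $\fp^+$. By a weight we mean a character of $T$.

For a $K$-dominant weight $\kappa$, let $\tau_\kappa$ be the representation of $K$ of highest weight $\kappa$. For an arithmetic subgroup $\Gamma\subset\bG(\bQ)$, the space $S_\kappa(\Gamma)$ of holomorphic cusp forms of weight $\kappa$ consists of the $K$-homomorphisms from $\tau_\kappa$ to the cusp forms on $\Gamma\backslash G$ killed by $\fp^-$. Such forms generate a discrete series exactly when $\kappa+\rho-\zeta$ is strictly dominant, and the formal degree is then
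\[ d(\kappa)=\prod_{\beta>0}\frac{\langle\kappa+\rho-\zeta,\beta^\vee\rangle}{\langle\rho,\beta^\vee\rangle}. \]
If $\Gamma$ is neat, we write $\Xb$ for a smooth projective toroidal compactification of $\Gamma\backslash G/K$ whose boundary $D$ has simple normal crossings, and $\cE_\kappa$ for the automorphic vector bundle of weight $\kappa$ on $\Xb$.

Fix a $K$-dominant weight $\lambda$ and a dominant weight $\mu\neq0$, and put
\[ \nu=\#\{\beta>0\mid\langle\mu,\beta^\vee\rangle\neq0\}. \]
If the ray $\lambda+j\mu$ lies in the range of the discrete series, the formal degree has order $j^\nu$ as $j\to\infty$. Our main theorem concerns all the rays which never enter this range.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be any arithmetic subgroup of $\bG(\bQ)$. Assume that there is a simple root $\alpha$ with
\begin{equation}\label{eq:wall}
\langle\mu,\alpha^\vee\rangle=0,\qquad\langle\lambda+\rho-\zeta,\alpha^\vee\rangle\leq0.
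\end{equation}
$(i)$ As $j\to\infty$, we have
\[ \dim_{\bC}S_{\lambda+j\mu}(\Gamma)=O(j^{\nu-1}). \]
$(ii)$ Assume also that $\Gamma$ is neat, that $\langle\lambda+\rho-\zeta,\alpha^\vee\rangle=0$, and that $\alpha$ is the only positive root orthogonal to $\mu$. Then $\dim_{\bC}H^i(\Xb,\cE_{\lambda+j\mu}(-D))=O(j^{\nu-1})$ for every $i$.
\end{theorem}

Part (i) covers every ray of holomorphic limits of discrete series. The group $\Gamma$ need not be cocompact or a congruence subgroup, and the Shimura variety need not be of abelian type. Examples are listed in the Appendix. The exponent cannot be lowered in general: for Siegel modular forms of degree two and weight $\det^2\otimes\mathrm{Sym}^j$ we have $\nu=3$, and the number of Yoshida lifts of level two grows like $j^2$ for even $j$ (see \cite{CG18}). The implied constant depends on $\Gamma$, $\lambda$ and $\mu$. We obtain no uniformity in the ray.

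Multiplicities outside the discrete series have been studied since DeGeorge and Wallach \cite{DW78}. For tempered representations, the known analytic methods save only a power of a logarithm (see the introduction of \cite{Mar12}). Power savings in the level were obtained by Duke \cite{Duk95} and Michel and Venkatesh \cite{MV02} for forms of weight one, by means of Galois representations with finite image, and by Calegari and Emerton \cite{CE09} for representations of cohomological type. In the weight aspect, Marshall \cite{Mar12} and Hu \cite{Hu21} obtained power savings for cohomological forms on $GL_2$ over a field with a complex place, and Fu \cite{Fu24} saved a full power. The last four papers use the completed cohomology of local systems. A limit of discrete series has singular infinitesimal character, so it contributes to the cohomology of no algebraic local system, and we know of no power saving in the weight for such representations in the literature.

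There are two reasons for treating the general case. First, the most familiar forms of irregular weight live on non-compact quotients, so the boundary has to be controlled. Second, no family of abelian varieties is available for the groups $E_6$ and $E_7$, so it is desirable to have an argument which depends only on the group.

The proof has four steps. We may pass to a subgroup of finite index, so we assume that $\Gamma$ is small in the sense of subsection \ref{subsec:bundles}. There we also fix a prime $p$ and an isomorphism $\bC\simeq\overline{\bQ}_p$. Let $Y\to\Xb$ be the bundle of flag varieties of $K_{\bC}$, and let $L_\kappa$ be the line bundle on $Y$ attached to $\kappa$.

We say that a line bundle $L$ on a complex projective variety has \emph{semiample reduction} if the variety has a flat projective model over the integers of a finite extension of $\bQ_p$, on which some positive power of $L$ extends to a line bundle whose restriction to the special fibre is globally generated. The first step, in section \ref{sec:reduction}, is the following.

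\begin{proposition}\label{prop:reduction}
For every dominant weight $\mu$, the line bundle $L_\mu$ has semiample reduction. In particular it is nef.
\end{proposition}

\noindent
For varieties of Hodge type, sections modulo $p$ of this kind are the fake Hasse invariants of Scholze \cite{Sch15} and Pilloni and Stroh \cite{PS16}. We construct them in general from the work of Diao, Lan, Liu and Zhu \cite{DLLZb}. The second step, in section \ref{sec:gap}, shows that any saving for such a line bundle is automatically a full power.

\begin{proposition}\label{prop:gap}
Let $E$ and $L$ be line bundles on an irreducible smooth projective variety $Y$, and let $\nu\geq1$. Assume that $L$ has semiample reduction and that $c_1(L)^{\nu+1}=0$ in $H^*(Y,\bQ)$.\\
$(i)$ If $h^0(E\otimes L^j)=o(j^\nu)$, then $h^0(E\otimes L^j)=O(j^{\nu-1})$.\\
$(ii)$ If $i>\dim Y-\nu$, then $h^i(E\otimes L^j)=O(j^{\nu-1})$.
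\end{proposition}

\noindent
We compute the cohomology by a finite complex of $p$-adic differential operators, and estimate their ranks by extending the counting argument of Fu \cite[\S3]{Fu24} from $\bP^1$ to $\bP^\nu$. The third step, in section \ref{sec:RR}, shows that the boundary never contributes to the leading term of the Riemann--Roch formula.

\begin{proposition}\label{prop:RR}
We have $c_1(L_\mu)^{\nu+1}=0$ and
\[ \chi(\Xb,\cE_{\lambda+j\mu}(-D))=\vol(\Gamma\backslash G)\,d(\lambda+j\mu)+O(j^{\nu-1}). \]
For every sufficiently large fixed $m$, we have
\[ \dim_{\bC}S_{\lambda+m\zeta+j\mu}(\Gamma)=\vol(\Gamma\backslash G)\,d(\lambda+m\zeta+j\mu)+O(j^{\nu-1}). \]
\end{proposition}

\noindent
In the fourth step, in section \ref{sec:small}, we multiply our forms into the weight $\lambda+m\zeta+j\mu$. The last formula shows that no mass escapes to the cusps in that weight, and we obtain the following.

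\begin{proposition}\label{prop:small}
If \eqref{eq:wall} holds, then $\dim_{\bC}S_{\lambda+j\mu}(\Gamma)=o(j^\nu)$.
\end{proposition}

\noindent
These propositions are combined in section \ref{sec:main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Automorphic vector bundles}\label{subsec:bundles}

Fix a prime $p$ such that $\bG$ splits over $\bQ_p$, and an isomorphism $\bC\simeq\overline{\bQ}_p$. Let $\mathbf{K}=\mathbf{K}^p\mathbf{K}_p$ be a neat level for the adjoint group, where $\mathbf{K}_p$ is the kernel of reduction modulo $p$ on a Chevalley model. Let $\Sb$ be a smooth projective toroidal compactification, with simple normal crossing boundary, of the Shimura variety of level $\mathbf{K}$. We call $\Gamma$ \emph{small} if it is neat and its image in the adjoint group lies in $\mathbf{K}$. Every arithmetic subgroup has a small subgroup of finite index. For small $\Gamma$ we choose $\Xb$ so that it maps to $\Sb$.

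We use the following facts from Mumford \cite{Mum77} and Harris \cite{Har90}. The bundle $\cE_\kappa$ is the canonical extension of the homogeneous bundle with fibre $\tau_\kappa^\vee$, and
\[ S_\kappa(\Gamma)=H^0(\Xb,\cE_\kappa(-D)). \]
The canonical extension of the cotangent bundle is $\Omega^1(\log D)$, so $\cE_\zeta=K_{\Xb}(D)$. Some positive power of $\cE_\zeta$ is globally generated. The top self-intersection of $\cE_\zeta$ equals $\vol(\Gamma\backslash G)$ times a positive constant depending only on $G$.

The flat bundle attached to a representation $V$ of $G_{\bC}$ extends to a bundle $\cV$ on $\Xb$ having a logarithmic connection with nilpotent residues. These extensions come from one principal $G_{\bC}$-bundle. The Hodge filtration extends to a filtration of $\cV$ by subbundles, whose graded pieces are canonical extensions. If $V_\mu$ is irreducible of highest weight $\mu$ and $V=V_\mu^\vee$, then the smallest non-zero step of the filtration is $\cE_\mu$.

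The flag bundle $\pi:Y\to\Xb$ has dimension equal to the number of positive roots. For $K$-dominant $\kappa$, the line bundle $L_\kappa$ is a quotient of $\pi^*\cE_\kappa$, and $R\pi_*L_\kappa=\cE_\kappa$. We write $D$ also for $\pi^*D$, so that $K_Y(D)=L_{\zeta-2\rho_c}$. In the $C^\infty$ category the principal bundle reduces to $K$, compatibly with the Hodge filtration. Then $Y$ is the quotient of the reduced bundle by $T$, and $L_\kappa$ is associated with the character $-\kappa$. For $\kappa$ in the root lattice, $Y$ and $L_\kappa$ are pulled back from the corresponding objects over $\Sb$.

We also quote the following fact.

\begin{proposition}[{\cite[Appendix B]{EV86}}]\label{prop:EV}
On a smooth projective variety, a vector bundle with an integrable logarithmic connection whose residues are nilpotent has trivial rational Chern classes.
\end{proposition}

\subsection{The Hodge--Tate filtration}\label{subsec:HT}

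Let $k$ be a sufficiently large finite extension of $\bQ_p$. We regard $\Sb_k$ as a log adic space, and write $\widehat{\cO}$ for the completed structure sheaf of its pro-Kummer \'etale site.

\begin{proposition}[\cite{DLLZb}, \cite{BP}, \cite{RC}]\label{prop:HT}
Let $\mu$ be a dominant weight in the root lattice. There are a Kummer \'etale $\bZ_p$-local system $\bV$ on $\Sb_k$, with $\bV/p\bV$ constant, and a surjection
\[ \bV\otimes_{\bZ_p}\widehat{\cO}\longrightarrow\cE_\mu\otimes\widehat{\cO}. \]
\end{proposition}

Here $\bV$ is a Tate twist of the local system attached to a lattice in $V_\mu^\vee$ stable under the Chevalley model. By \cite[\S5]{DLLZb}, which applies to all Shimura varieties, the untwisted local system is de Rham and corresponds to the filtered bundle $\cV$. The surjection is the projection to the last graded piece of the Hodge--Tate filtration. See \cite[\S4.4.38]{BP} and \cite[Lemma 2.2.4 and \S4]{RC}.

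We cover $\Sb_k$ by finitely many affinoids $U$ which have toric charts and on which $\cE_\mu$ is free. Adjoining roots of unity and roots of the coordinates, and trivializing $\bV$, we obtain a tower of finite Galois Kummer \'etale coverings $U_m\to U$. Its limit $U_\infty$ is log affinoid perfectoid. The union of the rings $\cO(U_m)$ is dense in $\widehat{\cO}(U_\infty)$, and the above map is surjective on sections over $U_\infty$ (\cite[\S\S5.3, 5.4, 6.1]{DLLZa}).

\subsection{Matrix coefficients}\label{subsec:coefficients}

Evaluating at a unit highest weight vector $v$ of $\tau_\kappa$, we identify $S_\kappa(\Gamma)$ with a space $\cH_\kappa$ of functions in $L^2(\Gamma\backslash G)$. We put
\[ B_\kappa(x)=\sum_a|F_a(x)|^2=\sup_{F\in\cH_\kappa,\ \|F\|\leq1}|F(x)|^2, \]
where $\{F_a\}$ is an orthonormal basis. For $g\in G$, let $k(g)$ be its middle component in the decomposition $\exp(\fp^+)K_{\bC}\exp(\fp^-)$, and put
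\[ \phi_\kappa(g)=\langle\tau_\kappa(k(g))v,v\rangle. \]
Then $\phi_{\kappa+\kappa'}=\phi_\kappa\phi_{\kappa'}$. We can write $g=k_1ak_2$ with $k_1,k_2\in K$ and $a=\exp\sum t_i(X_{\gamma_i}+X_{-\gamma_i})$, where the $\gamma_i$ are the strongly orthogonal roots of $\fp^+$. In these coordinates,
\begin{equation}\label{eq:cartan}
k(g)=k_1\exp\Big(-\sum_i(\log\cosh t_i)\,\gamma_i^\vee\Big)k_2.
\end{equation}
In particular $|\phi_\zeta|$ is bi-invariant under $K$, takes values in $(0,1]$, and tends to $0$ at infinity. Also, $\phi_{\lambda+m\zeta}$ is integrable for large $m$. We normalize the Haar measure by (ii) of the next proposition.

\begin{proposition}[Harish-Chandra \cite{HC56}, Godement \cite{God58}]\label{prop:HC}\ \\
$(i)$ A unit vector of $\cH_\kappa$ generates an irreducible representation containing $\tau_\kappa$ once, and its diagonal matrix coefficient is $\phi_\kappa$.\\
$(ii)$ If $t$ is real and $\kappa+t\zeta+\rho-\zeta$ is strictly dominant, then
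\[ \int_G|\phi_\kappa|^2|\phi_\zeta|^{2t}\,dg=d(\kappa+t\zeta)^{-1}. \]
$(iii)$ If $\phi_\kappa$ is integrable, then $B_\kappa(x)=d(\kappa)\sum_{\gamma\in\Gamma}\phi_\kappa(x^{-1}\gamma x)$, and the series converges absolutely.
\end{proposition}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop:reduction}}\label{sec:reduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Semiample reduction is preserved by pull-back, as one sees by taking the closure of the graph of the morphism. We may also replace $\mu$ by a multiple. Hence we assume that $\mu$ lies in the root lattice, and in this section $Y$ denotes the flag bundle over $\Sb_k$. We put $L=L_\mu$.

Fix a basis of $\bV/p\bV$. For each $U$ of subsection \ref{subsec:HT}, lift it to a basis of $\bV$ on $U_\infty$. Let $s_{U,0},\dots,s_{U,n}$ be the images of this basis under the map of Proposition \ref{prop:HT}.

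Let $y\in Y(\bC_p)$ lie above $U$. A lift of $\pi(y)$ to $U_\infty$ gives vectors $s_{U,i}(y)$ in the line $L_y$, and they are not all zero. We define a norm on $L_y$ by
\[ \max_i\|s_{U,i}(y)\|=1. \]
Two choices of $U$ and of the lift can be compared at a point of the fibre product of the two towers. There the two bases of $\bV$ differ by a matrix over $\bZ_p$ congruent to $1$ modulo $p$. Hence the norm is independent of the choices, and $s_i(y):=s_{U,i}(y)$ is well defined up to an error of norm at most $|p|$. We write $\equiv$ for equality up to such an error, in $L_y$ or in its powers.

\begin{lemma}\label{lem:norm}
There are an integer $e\geq1$ and rigid analytic sections $t_{U,i}$ of $L^e$ on $\pi^{-1}(U)$ such that $t_{U,i}(y)\equiv s_i(y)^e$ for all $y$ above $U$.
\end{lemma}

\begin{proof}
The members of a basis of $\cE_\mu$ on $U$ are combinations of the $s_{U,i}$ with coefficients in $\widehat{\cO}(U_\infty)$. So their norms in $L_y$ are bounded independently of $y$. By density, there are $m$ and sections $s_i'$ of $\cE_\mu$ on $U_m$ such that $s'_i(y)\equiv s_i(y)$ for every $y$ and every lift of $\pi(y)$ to $U_m$. Every Galois conjugate of $s_i'$ has the same property.

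Let $e_U$ be the order of the Galois group. The product of the conjugates of $s'_i$ is a section of $\mathrm{Sym}^{e_U}\cE_\mu$ on $U$, and its value in $L_y^{e_U}$ is $\equiv s_i(y)^{e_U}$. We take for $e$ a common multiple of the $e_U$, and raise these products to the power $e/e_U$.
\end{proof}

\noindent
\textbf{Proof of Proposition \ref{prop:reduction}.}
The sections $t_{U,i}$ generate $L^e$ on $\pi^{-1}(U)$. Therefore the sets
\[ Y_{U,i}=\{y\in\pi^{-1}(U)\mid \|t_{U,l}(y)\|\leq\|t_{U,i}(y)\|\text{ for all }l\} \]
form a finite covering of $Y$ by quasi-compact open subsets. On $Y_{U,i}$ we have $\|t_{U,i}\|=1$.

Start with any flat projective model of $Y$. By Raynaud's theory \cite[\S4]{BL93}, after a blow-up centred in the special fibre, the $Y_{U,i}$ are the generic fibres of the members of an open covering of the formal completion. Let $\cY$ be the normalization of this model. On the generic fibre of an open subset of its formal completion, every function bounded by $1$ is integral.

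The ratios $t_{U,i}/t_{U',l}$ have absolute value $1$ on $Y_{U,i}\cap Y_{U',l}$, so they are units. They define a formal line bundle with generic fibre $L^e$, which comes from a line bundle $\cL$ on $\cY$ by Grothendieck's existence theorem. Each $t_{U,i}$ is an integral section, and $t_{U,i}-t_{U',i}$ is divisible by $p$ by Lemma \ref{lem:norm}. So for each $i$ these sections glue modulo $p$, and the resulting $n+1$ sections generate $\cL$ on the special fibre.

Finally, $\cL$ has non-negative degree on the specialization of any curve of $Y$. Hence $L$ is nef. \hfill$\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop:gap}}\label{sec:gap}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We may replace $L$ by a power $L^e$, if we treat the bundles $E\otimes L^r$ with $0\leq r<e$ separately. So let $(\cY,\cL)$ be a model of $(Y,L)$ over the ring of integers $\fo$ of $k$, with $\cL$ globally generated on the special fibre $\cY_s$. After enlarging $k$, we extend $E$ to an $\fo$-flat coherent sheaf $\cE$. We write $\varpi$ for a uniformizer, and use a bar for reduction modulo $\varpi$.

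The special fibre has pure dimension $\dim Y$, and intersection numbers are constant in flat families. Since $c_1(L)^{\nu+1}=0$, the image of $\cY_s$ under the morphism given by $\cL$ has dimension at most $\nu$. So, after an unramified extension, $\cL$ is generated on $\cY_s$ by $\nu+1$ sections. For large $n$, the $p^n$-th powers of their local lifts agree modulo $p^2$. Replacing $\cL$ by $\cL^{p^n}$, we may thus assume that $\cL/p^2\cL$ is generated by global sections $s_0,\dots,s_\nu$. They define a morphism
\[ \ell:\cY_s\longrightarrow\bP^\nu,\qquad\ell^*\cO(1)=\overline{\cL}. \]

Put $R=\fo[x_0,\dots,x_\nu]$. Its part $R_j$ of degree $j$ has rank $r_j=\binom{j+\nu}{\nu}$. Let $M$ be a graded $R$-module whose homogeneous parts are $p$-adically complete and $p$-torsion free. By an \emph{operator} $R(-a)\to M$ we mean a map of the form
\[ f\longmapsto\sum_{I}(\partial^If)\,m_I,\qquad m_I\in M_{a+|I|},\quad m_I\to0, \]
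where $I$ runs over multi-indices and the convergence is $p$-adic. Evaluation on monomials shows that the map determines the $m_I$. Operators on a finite graded free module $P$ are defined summand by summand. They can be composed, by the Leibniz rule.

Let $\cW=R\langle\partial_0,\dots,\partial_\nu\rangle$ be the Weyl algebra, graded by $\deg\partial_i=-1$. Reduction of the coefficients gives an identification
\begin{equation}\label{eq:op}
\{\text{operators }P\to M\}/\varpi=\mathrm{Hom}_{\overline{\cW}}\big(\overline{P}\otimes_{\overline{R}}\overline{\cW},\ \overline{M}\otimes_{\overline{R}}\overline{\cW}\big)_0,
\end{equation}
which is compatible with composition.

The next lemma rests on a principle familiar from Berthelot's theory \cite{Ber00}: Taylor's formula compares any two lifts of a morphism given modulo $p^2$.

\begin{lemma}\label{lem:complex}
There is a bounded complex $P^\bullet$ of finite graded free $R$-modules, whose differentials are operators, such that $H^i(P_j^\bullet)\simeq H^i(\cY,\cE\otimes\cL^j)$ for all $i$ and all $j\geq0$.
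\end{lemma}

\begin{proof}
Take a finite affine covering of $\cY$. Let $C_j^\bullet$ be the $p$-adic completion of the alternating \v{C}ech complex of $\cE\otimes\cL^j$. By the theorem on formal functions, it computes $H^*(\cY,\cE\otimes\cL^j)$. Put $C=\bigoplus_{j\geq0}C_j$, with differential $\check d$. On each intersection of members of the covering, choose lifts of $s_0,\dots,s_\nu$. This makes each $C^q$ a graded $R$-module.

The differential is not $R$-linear. However, two lifts $s$ and $s'=s+p^2h$ satisfy
\[ f(s')=\sum_I(\partial^If)(s)\,\frac{p^{2|I|}}{I!}\,h^I,\qquad\frac{p^{2|I|}}{I!}\in p^{|I|}\bZ_p. \]
It follows that $\overline{C}$ is a complex of $\overline{R}$-modules. It also follows that, for every operator $u:P\to C^q$, the composite $\check d u$ is an operator, and that its reduction is obtained by applying $\check d$ to the coefficients of $\overline{u}$.

The cohomology of $\overline{C}$ is $\bigoplus_{j\geq0}H^*(\bP^\nu,R\ell_*\overline{\cE}(j))$, which is finitely generated over $\overline{R}$. By the syzygy theorem there is a quasi-isomorphism $\overline{P}\to\overline{C}$, where $\overline{P}$ is a bounded complex of finite graded free modules. Lift the terms of $\overline{P}$ to free $R$-modules, and put $Z=P[1]\oplus C$. Lift the differential of the mapping cone to a map $\Delta:Z\to Z$ which is $\check d$ on $C$ and is an operator on $P[1]$. Let $\delta$ be its component from $P[1]$ to $P[1]$.

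We now correct $\Delta$ so that $\Delta^2=0$. Suppose that $\Delta^2=\varpi^nu$ on $P[1]$, where $n\geq1$ and $u$ is an operator. Since $\Delta$ commutes with $\Delta^2$, we have $\Delta u=u\delta$. By \eqref{eq:op}, $\overline{u}$ is a morphism of degree two from the bounded free complex $\overline{P}[1]\otimes\overline{\cW}$ to $\overline{Z}\otimes\overline{\cW}$. The latter complex is acyclic, because $\overline{\cW}$ is free over $\overline{R}$. Hence $u\equiv\Delta h+h\delta\pmod\varpi$ for some operator $h:P[1]\to Z$ of degree one. Extending $h$ by zero on $C$, we get
\[ (\Delta-\varpi^nh)^2\equiv0\pmod{\varpi^{n+1}}. \]

In the limit we have $\Delta^2=0$. Each $Z_j$ is then a complex of complete torsion free modules which is acyclic modulo $\varpi$, so it is acyclic. Thus $P_j$ and $C_j$ have the same cohomology.
\end{proof}

We turn to the ranks of operators. The ring $A$ of operators $R\to R$ is the $p$-adic completion of the degree zero part $\cW_0$ of $\cW$. For the filtration by order, the graded ring of $\cW_0$ is generated by the products $x_i\xi_l$, where $\xi_l$ is the symbol of $\partial_l$. Hence $A$ is left and right Noetherian. The Euler operator $\theta=\sum x_i\partial_i$ is central in $A$. The monomials
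\[ x^I\partial^J\qquad(|I|=|J|,\ I_0J_0=0) \]
form a basis $\{e_b\}$ of $\cW_0$ over $\fo[\theta]$.

The action of $A$ on $R_j$ factors through the completion $A_j$ of $\cW_0/(\theta-j)$. Let $F_n\subset A_j$ be the span of the $e_b$ of order at most $n$. Then $F_nF_m\subset F_{n+m}$. The quotient $F_n/F_{n-1}$ has rank $r_n^2-r_{n-1}^2$, so $F_n$ has rank $r_n^2$. The graded ring of $\overline{A}_j$ is a subring of $\overline{\fo}[x,\xi]/(\sum x_i\xi_i)$, which is a domain since $\nu\geq1$. Therefore $\overline{A}_j$ and $A_j$ are domains. We write $a_j$ for the image in $A_j$ of an element $a\in A$.

\begin{lemma}\label{lem:rank1}
Let $a\in A$. As $j$ runs over the integers with $a_j\neq0$, the rank of $a$ on $R_j$ is $r_j+O(j^{\nu-1})$.
\end{lemma}

\begin{proof}
Write $a=\sum c_b(\theta)e_b$, where the $c_b$ tend to zero in the $p$-adic completion $\fo\langle\theta\rangle$ of $\fo[\theta]$. Let $\mathfrak{c}$ be the ideal which they generate. By the Artin--Rees lemma, there is $m$ such that $c_b\in\varpi\mathfrak{c}$ whenever $e_b$ has order greater than $m$. So, if $a_j\neq0$, we can divide $a_j$ by a power of $\varpi$ to obtain an element $a'\in A_j$ whose reduction is a non-zero element of $\overline{F}_m$. Here $m$ does not depend on $j$.

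Monomials of order greater than $j$ kill $R_j$, so $A_j$ and $F_j$ have the same image $\Lambda$ in $\End(R_j)$. The monomials $x^I\partial^J$ with $|I|=|J|=j$ act as non-zero multiples of the matrix units. Hence $\Lambda$ has rank $r_j^2$, and $F_j\to\Lambda$ is an isomorphism.

Let $j\geq m$, and let $f\in F_{j-m}$ have non-zero reduction. The reduction of $a'f$ is a non-zero element of $\overline{F}_j$, so $a'f$ has non-zero image in $\Lambda/\varpi\Lambda$. Thus left multiplication by $a'$ on $\End(R_j)$ has rank at least $r_{j-m}^2$. This means that
\[ \rank(a\mid R_j)\geq r_{j-m}^2/r_j=r_j+O(j^{\nu-1}).\qedhere \]
\end{proof}

We pass from elements to matrices by the Ore condition, as is done for Iwasawa algebras in \cite{BLLS14}.

\begin{lemma}\label{lem:rank2}
Let $u$ be an operator between finite graded free modules. Every infinite set of positive integers has an infinite subset on which the rank of $u$ in degree $j$ is $nr_j+O(j^{\nu-1})$, with a fixed integer $n$.
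\end{lemma}

\begin{proof}
On the summands of the source we compose $u$ with powers of $\partial_0$, which are surjective over $k$. On the summands of the target we compose it with powers of $x_0$, which are injective. The ranks do not change. After a shift of $j$, we may therefore assume that $u$ is a matrix over $A$.

Choose a non-principal ultrafilter on the given set. Let $\mathfrak{a}$ be the ideal of all $a\in A$ such that $a_j=0$ for almost all $j$, in the sense of the ultrafilter. Since each $A_j$ is a domain, $A/\mathfrak{a}$ is a Noetherian domain, and so it satisfies the Ore condition. Hence $u$ can be brought to echelon form modulo $\mathfrak{a}$ by finitely many row operations: permutations, additions of left multiples of rows, and left multiplications of a row by a non-zero element.

By Lemma \ref{lem:rank1}, each operation changes the rank by $O(j^{\nu-1})$ for almost all $j$. By the same lemma, an echelon matrix with $n$ pivots has rank $nr_j+O(j^{\nu-1})$ for almost all $j$.
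\end{proof}

\noindent
\textbf{Proof of Proposition \ref{prop:gap}.}
(i) Suppose that $h^0(E\otimes L^j)/j^{\nu-1}$ tends to infinity along an infinite set. We apply Lemma \ref{lem:rank2} to the differentials into and out of $P^0$ in Lemma \ref{lem:complex}. On an infinite subset we obtain
\[ h^0(E\otimes L^j)=nr_j+O(j^{\nu-1}) \]
with a fixed integer $n$. The hypothesis forces $n=0$, which is a contradiction.

(ii) The generic fibre of $\ell$ is empty or has dimension at most $\dim Y-\nu$. So $R^i\ell_*\overline{\cE}$ is supported on a proper closed subset of $\bP^\nu$. By semicontinuity and Serre vanishing, for large $j$ we have
\[ h^i(E\otimes L^j)\leq h^0(\bP^\nu,R^i\ell_*\overline{\cE}(j))=O(j^{\nu-1}). \]
\hfill$\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop:RR}}\label{sec:RR}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

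In this section all cohomology rings have rational coefficients. The map $\kappa\mapsto[\kappa]:=c_1(L_\kappa)$ extends to a homomorphism from the symmetric algebra of the weights to $H^*(Y)$. By Proposition \ref{prop:EV} applied to $\cV$, it kills the power sums of positive degree of the weights of every representation $V$. These span the invariants of positive degree of the Weyl group. So the homomorphism factors through the coinvariant algebra, which is the cohomology ring of the full flag variety of $G_{\bC}$. In that ring $\mu$ is pulled back from a flag variety of dimension $\nu$. Hence
\[ [\mu]^{\nu+1}=0. \]
On the boundary the exponent drops by one.

\begin{lemma}\label{lem:boundary}
Let $D_1$ be a component of the boundary of $\Xb$, and put $Y_1=\pi^{-1}(D_1)$. Then $[\mu]^\nu$ restricts to zero in $H^*(Y_1)$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ lies in the root lattice. Put $V=V_\mu^\vee$, and let $\cF\subset\bP(V)$ be the closed $G_{\bC}$-orbit. It has dimension $\nu$.

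Let $N$ be the logarithm of the monodromy around $D_1$. It is a non-zero rational element of the Lie algebra. Since $\bG$ is almost $\bQ$-simple, $N$ has a non-zero component in every simple factor, so it acts non-trivially on $V$. Let $W_\bullet$ be its weight filtration centred at $0$, and let $Q\subset G_{\bC}$ be the associated parabolic subgroup. Then $Q$ contains the centralizer of $N$, and $N$ lies in the nilradical of its Lie algebra. The subspace $W_{-1}V$ is non-zero, $Q$-stable and contained in $NV$. It contains a line fixed by a Borel subgroup of $Q$. Therefore
\[ \cF_0=\cF\cap\bP(W_{-1}V) \]
is a non-empty $Q$-stable closed subset of $\cF$.

Near a point of $D_1$, in a canonical trivialization, the connection form is a constant multiple of $\sum N_l\,dq_l/q_l$. Here the $q_l$ define the boundary components, the $N_l$ are commuting nilpotent elements, and $N_1=N$. So the residue reduces the structure group over $D_1$ to $Q$, compatibly with the connection. In the Levi quotient of $Q$ the term $N_1\,dq_1/q_1$ disappears. Hence every representation of the Levi quotient gives a bundle on $D_1$ with an integrable logarithmic connection with nilpotent residues. The components of the Chern characters of these representations span $H^*(BQ)$. By Proposition \ref{prop:EV}, the map $H^{>0}(BQ)\to H^*(D_1)$ is zero.

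Next we claim that, at each point of $D_1$, the smallest step $F^a=\cE_\mu$ of the Hodge filtration meets $NV$ trivially. By the nilpotent orbit theorem and \cite[Theorem 6.16]{Sch73}, the filtration $F'=\exp(\sum_{l\neq1}z_lN_l)F$ and $W_\bullet$ define a mixed Hodge structure when the $\mathrm{Im}\,z_l$ are large, and $N$ is a morphism of type $(-1,-1)$. Strictness gives $F'^a\cap NV=NF'^{a+1}=0$. The claim follows, because the $N_l$ commute with $N$.

As a $C^\infty$ bundle, $L_\mu$ is the subbundle of $\pi^*\cE_\mu\subset\pi^*\cV$ of extremal weight $-\mu$. Over $Y_1$ it thus defines a section of the bundle with fibre $\cF$ associated with our $Q$-bundle. By the claim, this section avoids $\cF_0$. It gives a ring homomorphism $H_Q^*(\cF)\to H^*(Y_1)$, which sends the class of the tautological line bundle to $[\mu]$. This homomorphism kills $H^{>0}(BQ)$, so it factors through $H^*(\cF)$ by the Leray--Hirsch theorem.

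It also kills the equivariant class of any irreducible component of $\cF_0$. The image of such a class in $H^*(\cF)$ is non-zero. By Poincar\'e duality, every non-zero ideal of $H^*(\cF)$ contains $H^{2\nu}(\cF)$. Hence $[\mu]^\nu=0$ on $Y_1$.
\end{proof}

\noindent
\textbf{Proof of Proposition \ref{prop:RR}.}
By the Riemann--Roch theorem,
\[ \chi(\Xb,\cE_\kappa(-D))=\int_Ye^{[\kappa]}\,e^{-D}\td(T_Y). \]
In $K$-theory we have $T_Y-T_Y(-\log D)=\sum_i(\cO(Y_i)-\cO)$, where the $Y_i$ are the components of the boundary. So $e^{-D}\td(T_Y)-\td(T_Y(-\log D))$ lies in the ideal generated by the classes of the $Y_i$. By Lemma \ref{lem:boundary}, its contribution for $\kappa=\lambda+j\mu$ is a polynomial in $j$ of degree less than $\nu$.

The Chern roots of $T_Y(-\log D)$ are the classes $[\beta]$ for the compact positive roots and $-[\beta]$ for the non-compact ones. The product $\prod_{\beta>0}(\beta/2)/\sinh(\beta/2)$ is invariant under the Weyl group, so it maps to $1$. Hence $\td(T_Y(-\log D))=e^{[\rho-\zeta]}$. The top degree part of the coinvariant algebra has dimension one, so there is a constant $v_\Gamma$ with
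\begin{equation}\label{eq:top}
\int_Ye^{[\eta]}=v_\Gamma\prod_{\beta>0}\frac{\langle\eta,\beta^\vee\rangle}{\langle\rho,\beta^\vee\rangle}
\end{equation}
for all $\eta$. The main term of $\chi(\Xb,\cE_\kappa(-D))$ is therefore $v_\Gamma d(\kappa)$.

We determine $v_\Gamma$. Put $\eta=t\zeta+2\rho_c$ in \eqref{eq:top} and compare the leading coefficients in $t$. This shows that $v_\Gamma$ is a fixed positive multiple of the top self-intersection of $\cE_\zeta$. So $v_\Gamma=c_0\vol(\Gamma\backslash G)$, where $c_0>0$ depends only on $G$. The same computation applies to a torsion free cocompact lattice $\Gamma_0\subset G$, which exists by \cite{Bor63}. By Kodaira vanishing,
\[ \dim S_{m\zeta}(\Gamma_0)=c_0\vol(\Gamma_0\backslash G)\,d(m\zeta)\qquad(m\geq2). \]
On the other hand, $|\phi_\zeta(x^{-1}\gamma x)|<1$ for $1\neq\gamma\in\Gamma_0$. So Proposition \ref{prop:HC} (iii) and dominated convergence show that $\dim S_{m\zeta}(\Gamma_0)/d(m\zeta)$ tends to $\vol(\Gamma_0\backslash G)$. Hence $c_0=1$, and the first formula is proved.

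For the second formula, write
\[ L_{\lambda+m\zeta+j\mu}(-D)=K_Y\otimes L_\eta,\qquad\eta=\lambda+(m-1)\zeta+2\rho_c+j\mu. \]
If $m$ is large, then $\eta$ is strictly dominant for all $j\geq0$. So $L_\eta$ is nef by Proposition \ref{prop:reduction}, and it is big by \eqref{eq:top}. The higher cohomology vanishes by the Kawamata--Viehweg theorem. The second formula now follows from the first, applied to $\lambda+m\zeta$. \hfill$\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop:small}}\label{sec:small}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Put $\kappa_j=\lambda+j\mu$. For real $t$ we have
\[ d(\kappa_j+t\zeta)=c(t)j^\nu+O(j^{\nu-1}), \]
where $c(t)$ is a positive constant times the product of $\langle\lambda+t\zeta+\rho-\zeta,\beta^\vee\rangle$ over the positive roots $\beta$ orthogonal to $\mu$. For a compact simple root this factor is a positive constant. For a non-compact simple root it is an increasing linear function of $t$.

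Let $t_0$ be the largest zero of the factors belonging to simple roots orthogonal to $\mu$. By \eqref{eq:wall} we have $t_0\geq0$, and clearly $c(t_0)=0$. If $t>t_0$, then $c(t)>0$, and $\kappa_j+t\zeta+\rho-\zeta$ is strictly dominant for large $j$.

Let $G_\mu\subset G$ be the stabilizer of the highest weight line of $V_\mu$. We call $x\in G$ \emph{generic} if $x^{-1}\gamma x\notin G_\mu$ for all $\gamma\in\Gamma$ other than $1$.

\begin{lemma}\label{lem:generic}
We have $|\phi_\mu(g)|\leq1$, and equality implies $g\in G_\mu$. Almost every $x$ is generic.
\end{lemma}

\begin{proof}
We regard $\tau_\mu$ as the subspace of $V_\mu$ killed by $\fp^+$. Its weights $\eta$ satisfy $\langle\eta,\gamma_i^\vee\rangle\geq0$, so \eqref{eq:cartan} gives $|\phi_\mu|\leq1$. Suppose that equality holds at $g=k_1ak_2$. Then $k_1k_2v\in\bC v$, and $k_2v$ is killed by $\gamma_i^\vee$ whenever $t_i\neq0$. Since $k_2v$ is also killed by $X_{\gamma_i}$, it is killed by the corresponding $\mathfrak{sl}_2$. Hence it is fixed by $a$, and $gv\in\bC v$.

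For fixed $\gamma$, the condition $x^{-1}\gamma x\in G_\mu$ defines a real analytic subset of the connected group $G$. If it has positive measure, it is all of $G$. Then $\gamma$ acts trivially on the closed orbit in $\bP(V_\mu)$, so it is central in some simple factor of $G_{\bC}$. As $\bG$ is almost $\bQ$-simple, $\gamma$ is central. As $\Gamma$ is neat, $\gamma=1$.
\end{proof}

The next lemma uses truncated matrix coefficients, as in \cite{DW78}.

\begin{lemma}\label{lem:pointwise}
If $x$ is generic, then $B_{\kappa_j}(x)=o(j^\nu)$.
\end{lemma}

\begin{proof}
Fix $t>t'>t_0$. For $\varepsilon>0$, let $\Omega$ be the compact set where $|\phi_\zeta|\geq\varepsilon$, and put $I_j=\int_\Omega|\phi_{\kappa_j}|^2dg$. By Proposition \ref{prop:HC} (ii), for large $j$ we have
\[ I_j\geq\int_\Omega|\phi_{\kappa_j}|^2|\phi_\zeta|^{2t}\,dg\geq\frac1{d(\kappa_j+t\zeta)}-\frac{\varepsilon^{2(t-t')}}{d(\kappa_j+t'\zeta)}. \]
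We fix $\varepsilon$ so small that $I_j\geq(2c(t)j^\nu)^{-1}$ for large $j$.

Let $f_j$ be equal to $\overline{\phi_{\kappa_j}}$ on $\Omega$ and to zero elsewhere. Let $F\in\cH_{\kappa_j}$ be a unit vector. Consider the integral over $g\in\Omega$ of the orthogonal projections onto the right translates of $F$ by $g$. It commutes with $K$. By Proposition \ref{prop:HC} (i), it multiplies $F$ by a scalar, and this scalar is $I_j$. Thus
\[ I_jF(x)=\int_Gf_j(g)F(xg)\,dg=\int_{\Gamma\backslash G}F(y)\sum_{\gamma\in\Gamma}f_j(x^{-1}\gamma y)\,dy. \]
The Cauchy--Schwarz inequality gives
\[ I_j^2B_{\kappa_j}(x)\leq\sum_{\gamma\in\Gamma}\int_G|f_j(x^{-1}\gamma xg)f_j(g)|\,dg. \]

Only a finite set of $\gamma$, independent of $j$, contributes. The term $\gamma=1$ is $I_j$. If $\gamma\neq1$, then $g$ and $x^{-1}\gamma xg$ never both lie in $G_\mu$. By Lemma \ref{lem:generic}, the product $|\phi_\mu(x^{-1}\gamma xg)\phi_\mu(g)|$ is then bounded on $\Omega$ by a constant less than $1$. Since $\phi_{\kappa_j}=\phi_\lambda\phi_\mu^j$, these terms decrease exponentially in $j$. Hence
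\[ \limsup_{j\to\infty}B_{\kappa_j}(x)/j^\nu\leq2c(t). \]
The lemma follows on letting $t$ tend to $t_0$.
\end{proof}

\noindent
\textbf{Proof of Proposition \ref{prop:small}.}
Choose $m$ such that Proposition \ref{prop:RR} applies, $\phi_{\lambda+m\zeta}$ is integrable, and $\cE_{m\zeta}$ is generated by global sections $g_1,\dots,g_r$. We regard the $g_i$ as functions on $\Gamma\backslash G$, and put $w=\sum|g_i|^2$.

The function $w$ is bounded below by a constant $w_0>0$. Indeed, on a punctured polydisc at the boundary, the Ahlfors--Schwarz lemma bounds the invariant volume form by a multiple of the Poincar\'e volume form. So the norm of a local generator of $K_{\Xb}(D)$ is bounded below, and the assertion follows from the compactness of $\Xb$.

Put $b_j=B_{\kappa_j+m\zeta}/j^\nu$. In the series of Proposition \ref{prop:HC} (iii) for the weight $\kappa_j+m\zeta$, the terms are dominated by those for $j=0$. If $x$ is generic, the terms with $\gamma\neq1$ tend to zero. Hence $b_j\to c(m)$ almost everywhere. By Proposition \ref{prop:RR}, we also have
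\[ \int_{\Gamma\backslash G}b_j\longrightarrow c(m)\vol(\Gamma\backslash G). \]
By Scheff\'e's lemma, $b_j$ converges in $L^1(\Gamma\backslash G)$.

If $F\in\cH_{\kappa_j}$, then $g_iF\in\cH_{\kappa_j+m\zeta}$. So the norm $\|F\|_w^2=\int w|F|^2=\sum\|g_iF\|^2$ is finite. Take a basis $\{F_a\}$ of $\cH_{\kappa_j}$ which is orthonormal for this norm, and put
\[ u_j(x)=j^{-\nu}w(x)\sum_a|F_a(x)|^2=j^{-\nu}\sup_{\|F\|_w\leq1}\sum_i|g_i(x)F(x)|^2. \]
The integral of $u_j$ is $j^{-\nu}\dim S_{\kappa_j}(\Gamma)$. The second expression shows that
\[ 0\leq u_j\leq b_j,\qquad u_j\leq w_0^{-1}w\,B_{\kappa_j}/j^\nu. \]
By Lemma \ref{lem:pointwise}, $u_j$ tends to zero almost everywhere. Since it is dominated by a sequence which converges in $L^1$, its integral tends to zero. \hfill$\square$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
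%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The spaces in the theorem do not depend on the compactification, and they inject into the corresponding spaces for a subgroup of finite index (see \cite[\S2]{Har90}). So we may assume that $\Gamma$ is small. Put $E=L_\lambda(-D)$ and $L=L_\mu$. Then
\[ H^i(\Xb,\cE_{\lambda+j\mu}(-D))=H^i(Y,E\otimes L^j). \]

By Propositions \ref{prop:reduction} and \ref{prop:RR}, the line bundle $L$ satisfies the assumptions of Proposition \ref{prop:gap}. By Proposition \ref{prop:small}, we have $h^0(E\otimes L^j)=o(j^\nu)$. Hence Proposition \ref{prop:gap} (i) gives the assertion (i).

In the situation of (ii), we have $\dim Y=\nu+1$ and $d(\lambda+j\mu)=0$. The bound holds for $i=0$ by (i), and for $i\geq2$ by Proposition \ref{prop:gap} (ii). The Euler characteristic is $O(j^{\nu-1})$ by Proposition \ref{prop:RR}. So the bound also holds for $i=1$. \hfill$\square$

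%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}\label{sec:appendix}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The table shows Theorem \ref{thm:main} (i) for one ray in each type. The simple roots $\alpha_i$ and the fundamental weights $\omega_i$ are numbered as in Bourbaki, and $\alpha$ is the non-compact simple root. The weight $\lambda$ is any $K$-dominant weight with $\langle\lambda+\rho-\zeta,\alpha^\vee\rangle\leq0$. The case of equality is that of the limits of discrete series.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l||c|c|c|c|}\hline
$G$ & $\alpha$ & $\mu$ & $\nu$ & $\dim S_{\lambda+j\mu}(\Gamma)$\\ \hline\hline
$SU(a,b)$, $a\geq2$, $b\geq1$ & $\alpha_a$ & $\omega_1$ & $a+b-1$ & $O(j^{a+b-2})$\\ \hline
$Sp(2n,\bR)$, $n\geq2$ & $\alpha_n$ & $\omega_1$ & $2n-1$ & $O(j^{2n-2})$\\ \hline
$Spin(2,n)$, $n\geq5$ & $\alpha_1$ & $\omega_2$ & $2n-3$ & $O(j^{2n-4})$\\ \hline
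$Spin^*(2n)$, $n\geq5$ & $\alpha_n$ & $\omega_1$ & $2n-2$ & $O(j^{2n-3})$\\ \hline
$E_{6(-14)}$ & $\alpha_1$ & $\omega_6$ & $16$ & $O(j^{15})$\\ \hline
$E_{7(-25)}$ & $\alpha_7$ & $\omega_1$ & $33$ & $O(j^{32})$\\ \hline
\end{tabular}
\end{center}

\begin{thebibliography}{BLLS14}

\bibitem[BLLS14]{BLLS14} N. Bergeron, P. Linnell, W. L\"uck and R. Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014).

\bibitem[Ber00]{Ber00} P. Berthelot, \emph{$\mathcal{D}$-modules arithm\'etiques II. Descente par Frobenius}, M\'em. Soc. Math. Fr. 81 (2000).

\bibitem[Bor63]{Bor63} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem[BL93]{BL93} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid geometry I. Rigid spaces}, Math. Ann. 295 (1993).

\bibitem[BP]{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.

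\bibitem[CE09]{CE09} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CG18]{CG18} F. Cl\'ery and G. van der Geer, \emph{On vector-valued Siegel modular forms of degree $2$ and weight $(j,2)$}, with two appendices by G. Chenevier, Doc. Math. 23 (2018).

\bibitem[DW78]{DW78} D. DeGeorge and N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. 107 (1978).

\bibitem[DLLZa]{DLLZa} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic adic spaces: some foundational results}, in: $p$-adic Hodge Theory, Singular Varieties, and Non-Abelian Aspects, Springer, 2023.

\bibitem[DLLZb]{DLLZb} H. Diao, K.-W. Lan, R. Liu and X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).

\bibitem[Duk95]{Duk95} W. Duke, \emph{The dimension of the space of cusp forms of weight one}, Int. Math. Res. Not. (1995).

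\bibitem[EV86]{EV86} H. Esnault and E. Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. 86 (1986).

\bibitem[Fu24]{Fu24} W. Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024); arXiv:2201.11190.

\bibitem[God58]{God58} R. Godement, Expos\'es 5--10, S\'eminaire Henri Cartan 10 (1957/58), \emph{Fonctions automorphes}.

\bibitem[HC56]{HC56} Harish-Chandra, \emph{Representations of semisimple Lie groups V, VI}, Amer. J. Math. 78 (1956).

\bibitem[Har90]{Har90} M. Harris, \emph{Automorphic forms of $\overline{\partial}$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).

\bibitem[Hu21]{Hu21} Y. Hu, \emph{Multiplicities of cohomological automorphic forms on $GL_2$ and mod $p$ representations of $GL_2(\bQ_p)$}, J. Eur. Math. Soc. 23 (2021).

\bibitem[Mar12]{Mar12} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $GL_2$}, Ann. of Math. 175 (2012).

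\bibitem[MV02]{MV02} P. Michel and A. Venkatesh, \emph{On the dimension of the space of cusp forms associated to $2$-dimensional complex Galois representations}, Int. Math. Res. Not. (2002).

\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem[PS16]{PS16} V. Pilloni and B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).

\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\end{thebibliography}

\end{document}
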